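\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.0in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\dv}{div}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{notation}[equation]{Notation}
\newtheorem{condition}{Condition}
\renewcommand{\thecondition}{\Alph{condition}}

\title{Stability thresholds of Fano manifolds in families}
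\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study how the stability threshold varies among smooth Fano varieties. To a smooth curve in a projective space we attach a Fano manifold whose stability threshold is a fractional linear function of the expected order of vanishing along the curve. Using curves on blow-ups of the plane at ten points, we deduce that in every sufficiently large dimension the stability threshold takes infinitely many values on a single smooth family of K\"ahler--Einstein Fano manifolds. Hence the finiteness conjecture of Blum and Liu fails even when all fibers are smooth.
\end{abstract}

\maketitle

\section{Introduction}

We work over $\CC$. Let $X$ be a Fano manifold, and put $R_k=H^0(X,-kK_X)$ and $M_k=\dim R_k$. A divisorial valuation $v$ on $X$ has a log discrepancy $A_X(v)$ and an \emph{expected order of vanishing}
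\begin{equation*}
 S(v)=\lim_{k\to\infty}S_k(v),\qquad S_k(v)=\max\ \frac{1}{kM_k}\sum_{i=1}^{M_k}v(f_i),
\end{equation*}
where the maximum is taken over the bases $f_1,\dots,f_{M_k}$ of $R_k$. The \emph{stability threshold} of $X$ was introduced in \cite{FO18}. By \cite{BJ20} it is equal to
\begin{equation*}
 \delta(X)=\inf_v \frac{A_X(v)}{S(v)}.
\end{equation*}
The same definition applies to Fano varieties with klt singularities. The variety $X$ is K-semistable exactly when $\delta(X)\geqslant 1$, and uniformly K-stable exactly when $\delta(X)>1$, see \cite{FO18,BJ20}. In the second case a smooth $X$ carries a K\"ahler--Einstein metric, see for instance \cite{BBJ21}.

The behavior of $\delta$ under deformations is one of the foundations of the moduli theory of Fano varieties. For a $\QQ$-Gorenstein family of klt Fano varieties of dimension $n$ over a normal base, the following facts are known.
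\begin{itemize}
 \item The stability threshold is constant on very general fibers, by \cite{CP21}.
 \item It is lower semicontinuous in the Zariski topology, by \cite[Theorem B]{BL22}.
 \item The function $\min\{\delta,1\}$ is constructible, by \cite[Theorem 1.1]{BLX22}. This gives the openness of K-semistability, which was also proved in \cite{Xu20}.
 \item The function $\min\{\delta,\frac{n+1}{n}\}$ is constructible, by \cite[Corollary 3.7]{LXZ22}.
\end{itemize}
Blum and Liu conjectured that $\delta$ itself takes only finitely many values in such a family \cite[Conjecture 1.2]{BL22}.

This paper is about the case of smooth fibers. Fano manifolds of a given dimension form a bounded family \cite{KMM92}, so in this case the conjecture says that \emph{Fano manifolds of a given dimension have only finitely many stability thresholds}. We show that this is false.

Our first result turns an invariant of a curve into a stability threshold. The curves we use are the following.

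\begin{condition}\label{condA}
 Fix positive integers $d\geqslant 3$, $e$ and $\gamma$. A curve $W\subset\PP^d$ satisfies Condition \ref{condA} if
 \begin{itemize}
  \item[(1)] $W$ is smooth and irreducible of degree $\gamma$;
  \item[(2)] the twisted ideal sheaf $\cI_W(e)$ is globally generated.
 \end{itemize}
\end{condition}

Let $H$ be the hyperplane class and $E$ the exceptional divisor on the blow-up of $\PP^d$ along $W$. The expected order of vanishing of $\cO_{\PP^d}(1)$ along $W$ is
\begin{equation*}
 S(W)=\int_0^\infty \vol(H-\tau E)\,d\tau .
\end{equation*}

\begin{theorem}\label{thm_formula}
 Fix $d$, $e$ and $\gamma$. For every sufficiently large $n$ there are a smooth projective toric variety $P$ of dimension $n$, a line bundle $\mathcal{M}$ on $P$ and positive rational numbers $c_1$, $c_2$ with the following property. Every curve $W$ satisfying Condition \textup{\ref{condA}} determines a linear subspace $\cL_W\subset H^0(P,\mathcal{M}^{\otimes 2})$ such that the double cover $X\to P$ defined by a general element of $\cL_W$ is a Fano manifold with
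 \begin{equation*}
  \delta(X)=\frac{1}{c_1+c_2\,S(W)}>1 .
 \end{equation*}
\end{theorem}

The variety $P$ is a projective bundle over a projective space of very large dimension. Its twists are chosen so that most pluri-anticanonical sections vanish to high order along one subbundle. The branch divisor is smooth, but its intersection with this subbundle is very singular, and the singularity remembers $W$. This produces a valuation $w$ on $X$ for which $S(w)$ is an affine function of $S(W)$. The main step is to prove that $w$ computes $\delta(X)$. For this we follow the method of Abban and Zhuang \cite{AZ22}, which combines bases compatible with two filtrations with inversion of adjunction.

Our second result provides curves for which $S(W)$ jumps on a dense set of parameters.

\begin{theorem}\label{thm_curves}
 For suitable $d$, $e$ and $\gamma$ there are a smooth irreducible variety $T$, a smooth family of curves $W_t\subset\PP^d$, $t\in T$, satisfying Condition \textup{\ref{condA}}, and a real number $S_0$ such that $S(W_t)=S_0$ for very general $t$, while $S(W_t)>S_0$ for all $t$ in a Zariski dense subset of $T$.
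\end{theorem}

The curves $W_t$ lie on blow-ups of the plane at ten points. Lesieutre \cite{Les14} found a real divisor class on these surfaces, an eigenvector of a Cremona action, which is nef for very general points and fails to be nef along countably many hypersurfaces. We need a class with this behavior whose coordinates are quadratic irrationalities, and we construct one directly. We then pass from the surface to the blow-up of a curve lying on it, as in \cite{CEL01}, and show that the failure of nefness changes the volume.

The two theorems together give the main result.

\begin{theorem}\label{thm_main}
 For every sufficiently large $n$ there are a smooth projective family $\mathcal{X}\to B$ of $n$-dimensional K\"ahler--Einstein Fano manifolds over a smooth irreducible base and a real number $\delta_\infty>1$ such that
 \begin{itemize}
  \item[\textup{(1)}] the set $\{b\in B\mid \delta(\mathcal{X}_b)\geqslant\delta_\infty\}$ and its complement are both Zariski dense, so that neither is constructible;
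  \item[\textup{(2)}] there is a sequence of fibers whose stability thresholds strictly increase to $\delta_\infty$.
 \end{itemize}
 In particular, the set of stability thresholds of Fano manifolds of dimension $n$ is infinite and does not satisfy the ascending chain condition.
\end{theorem}

We have not tried to make the dimension small. Our manifolds have Picard number at least two, and we do not know what happens in Picard number one.

Section \ref{sect_prelim} collects facts on filtrations, log canonical pairs and volumes. Theorem \ref{thm_formula} is proved in Section \ref{sect_formula}. In Section \ref{sect_ten} we construct the curves and prove Theorems \ref{thm_curves} and \ref{thm_main}.

\setcounter{tocdepth}{1}
\tableofcontents

\section{Preliminaries}\label{sect_prelim}

\subsection{Filtrations and stability thresholds}
A basis of a finite-dimensional vector space is \emph{compatible} with a filtration if every step of the filtration is spanned by a part of the basis. Any two filtrations have a common compatible basis, see \cite[Lemma 3.1]{AZ22}. The maximum defining $S_k(v)$ is attained on every basis compatible with the filtration of $R_k$ by the values of $v$.

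Similarly, $S(W)$ is the limit as $j\to\infty$ of the mean of $\ord_W(h)/j$, where $h$ runs over a basis of $H^0(\PP^d,\cO(j))$ compatible with $\ord_W$, see \cite{BJ20}. In particular $S(W)\leqslant 1$.

\begin{theorem}[{\cite[Theorem B]{BL22}}]\label{thm_lsc}
 Let $\mathcal{X}\to B$ be a smooth projective family of Fano manifolds over a normal variety. For every real number $c$ the set $\{b\in B\mid\delta(\mathcal{X}_b)>c\}$ is Zariski open.
\end{theorem}

\subsection{Log canonical pairs on double covers}
We abbreviate log canonical to lc. For a function $G$ on a smooth variety, $\lct_p(G)$ is its log canonical threshold at $p$; it is infinite if $G(p)\neq0$. We use the following standard facts.
\begin{itemize}
 \item[(L1)] Let $V$ be a normal Gorenstein variety, $V'\subset V$ a normal Cartier divisor and $D$ an effective $\QQ$-Cartier divisor having no common component with $V'$. If $(V',D|_{V'})$ is lc at a point, then so is $(V,V'+D)$ \cite{Kaw07}. Also, restricting $G$ to a smooth subvariety through $p$ does not increase $\lct_p(G)$ \cite[Section 9.5]{Laz04}.
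 \item[(L2)] On a smooth variety, an effective $\QQ$-divisor of multiplicity at most $1$ at $p$ is lc at $p$ \cite[Section 9.5]{Laz04}. A convex combination of lc divisors is lc.
 \item[(L3)] If $G_1$ and $G_2$ are functions of disjoint sets of variables vanishing at the origin, then $\lct_0(G_1+G_2)=\min\{1,\lct_0(G_1)+\lct_0(G_2)\}$ \cite[Proposition 8.21]{Kol97}.
 \item[(L4)] If $U$ is smooth and $\dv G$ is reduced, then $V=\{y^2=G\}$ is normal and Gorenstein. The log discrepancy of a divisorial valuation on $V$ equals that of its restriction to $U$ with respect to $(U,\frac12\dv G)$, see \cite[Proposition 5.20]{KM98} and its proof.
\end{itemize}
The \emph{norm} of a function $g_0+yg_1$ on $\{y^2=G\}$ is $\Nm(g_0+yg_1)=g_0^2-Gg_1^2$.

\begin{lemma}\label{lemma_local}
 Let $p$ be a point of a smooth variety $U_0$, and let $G,\varphi_1,\dots,\varphi_l$ be regular functions near $p$. Assume that the $\varphi_i$ vanish at $p$ and have independent differentials. Put
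 \begin{equation*}
  U_i=\{\varphi_1=\dots=\varphi_i=0\},\qquad V_i=\{y^2=G\}\subset U_i\times\mathbb{A}^1,
 \end{equation*}
 and assume that $\lct_p(G|_{U_l})\geqslant\frac{r+1}{2r}$ for a positive integer $r$. Then all $V_i$ are normal above $p$.

 Let $g_i$ be regular functions on $V_i$ and $\alpha_i\geqslant 0$ integers such that $\varphi_i^{-\alpha_i}g_{i-1}$ is regular and restricts to $g_i$ on $V_i$, for $1\leqslant i\leqslant l$. Assume that $\Nm(g_l)\neq0$ and that a rational number $t>0$ satisfies
 \begin{equation*}
  t\alpha_i\leqslant 1\ \text{ for all } i,\qquad t\cdot\mult_p\Nm(g_l)\leqslant\frac1{r+1}.
 \end{equation*}
 Then $(V_0,t\dv g_0)$ is lc at the points above $p$.
\end{lemma}

\begin{proof}
 By (L1) we have $\lct_p(G|_{U_i})>\frac12$ for all $i$. So $G|_{U_i}$ has a reduced divisor near $p$, and $V_i$ is normal there.

 The divisors $\frac{r+1}{2r}\dv G$ and $(r+1)t\dv\Nm(g_l)$ on $U_l$ are lc at $p$, the second one by (L2). Their convex combination with weights $\frac r{r+1}$ and $\frac1{r+1}$ is $\frac12\dv G+t\dv\Nm(g_l)$. Since $g_l$ divides its norm, (L4) shows that $(V_l,t\dv g_l)$ is lc above $p$.

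 Suppose that $(V_i,t\dv g_i)$ is lc above $p$. By (L1) the same holds for
 \begin{equation*}
  \bigl(V_{i-1},\ V_i+t\dv(\varphi_i^{-\alpha_i}g_{i-1})\bigr).
 \end{equation*}
 This boundary is at least $t\dv g_{i-1}$, because $t\alpha_i\leqslant1$. We conclude by descending induction.
\end{proof}

\subsection{Volumes on the blow-up of a curve}
For a divisor $D$ on a projective variety $Y$ of dimension $d$ put
\begin{equation*}
 \widehat h^i(D)=\limsup_{k\to\infty}\frac{h^i(Y,kD)}{k^d/d!}.
\end{equation*}
These functions extend to continuous homogeneous functions on $N^1(Y)_{\mathbb{R}}$ \cite{Kur06}, and $\widehat h^0=\vol$.

\begin{theorem}[{\cite[Theorem 4.1]{dFKL07}}]\label{thm_dfkl}
 Let $D$ be a Cartier divisor and $A$ a very ample divisor on a projective variety. If $\widehat h^i(D-\eta A)=0$ for all $i>0$ and all sufficiently small $\eta\geqslant0$, then $D$ is ample.
\end{theorem}

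\begin{lemma}\label{lemma_volume}
 Let $Z\subset\PP^d$ be a smooth surface such that $\cI_Z(e_0)$ is globally generated, where $d\geqslant3$. Let $W\subset Z$ be a smooth irreducible curve, and let $Y$ be the blow-up of $\PP^d$ along $W$. Let $0<\varepsilon<1/e_0$ be a real number with $(H-\varepsilon W)\cdot H>0$ on $Z$. Then $H-\varepsilon W$ is nef on $Z$ if and only if
 \begin{equation}\label{eq_vol}
  \vol(H-\tau E)=(H-\tau E)^d\quad\text{for all }0<\tau<\varepsilon .
 \end{equation}
\end{lemma}

\begin{proof}
 Put $D_\tau=H-\tau E$. We identify $Z$ with its strict transform in $Y$, so that $E|_Z=W$, and we denote by $\cI$ its ideal sheaf in $Y$. In local coordinates adapted to $W\subset Z$ one sees that $\cI_Z\cdot\cO_Y=\cI(-E)$. Hence $\cI(e_0H-E)$ is globally generated.

 It follows that $D_\tau$, for $0\leqslant \tau\leqslant 1/e_0$, is non-negative on every curve not contained in $Z$. So if $H-\varepsilon W$ is nef on $Z$, then $D_\tau$ is nef for $0\leqslant\tau\leqslant\varepsilon$, and \eqref{eq_vol} holds.

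 For the converse, fix a rational number $\tau\in(0,\varepsilon)$. We claim that $\widehat h^i(D_\tau)=0$ for $i\geqslant2$. Let $k$ be large and such that $j=k\tau$ is an integer. Blow up $Z$ in $Y$ and let $E'$ be the exceptional divisor. Then
 \begin{equation*}
  kD_\tau-jE'=j(e_0H-E-E')+(k-je_0)H
 \end{equation*}
 is a multiple of a fixed nef divisor. By \cite[Theorem 1.4.40]{Laz04} we get
 \begin{equation*}
  h^i\bigl(Y,\cI^j(kD_\tau)\bigr)=O(k^{d-1})\quad\text{for }i>0 .
 \end{equation*}
 For $0\leqslant l<j$ the sheaf $(\cI^l/\cI^{l+1})(kD_\tau)$ is a quotient of a sum of copies of
 \begin{equation*}
  \cO_Z\bigl((k-le_0)H-(j-l)W\bigr).
 \end{equation*}
 The degree of this line bundle with respect to $H$ is an affine function of $l$, and at $l=0$ and $l=j$ it is a fixed positive multiple of $k$. By Serre duality its $H^2$ vanishes for $k$ large, uniformly in $l$. On a surface this vanishing passes to quotients. The claim follows.

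 By Riemann--Roch we now have $\widehat h^1(D_\tau)=\vol(D_\tau)-D_\tau^d$. If \eqref{eq_vol} holds, then $\widehat h^i(D_\tau)=0$ for all $i>0$ and all $\tau\in(0,\varepsilon)$. Given a rational $\tau$ in this interval, choose a rational $\tau_0\in(0,\tau)$ with $D_{\tau_0}$ ample. For small $\eta\geqslant0$ the class $D_\tau-\eta D_{\tau_0}$ is a positive multiple of some $D_{\tau'}$ with $\tau'\in(0,\varepsilon)$. So $D_\tau$ is ample by Theorem \ref{thm_dfkl}. Letting $\tau$ tend to $\varepsilon$ and restricting to $Z$, we see that $H-\varepsilon W$ is nef.
\end{proof}

\section{Proof of Theorem \ref{thm_formula}}\label{sect_formula}

\subsection{Construction}
Given $d$, $e$ and $\gamma$, we put
\begin{equation*}
 r=de+1,\qquad b=16\,e\,(\gamma+1)\,r\,(r+1).
\end{equation*}
We choose integers $s$ and $a$ with $s\equiv1-d-r \pmod e$ and $1\leqslant a\leqslant2be$, and put
\begin{equation*}
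 q=d+s+r,\qquad N=b(s+2r-1)+a-1,\qquad n=N+q .
\end{equation*}
Thus $e$ divides $q-1$. Since $N$ grows linearly with $s$, we may take $s$ so large that
\begin{equation}\label{eq_s}
 s\geqslant8er,\qquad q\geqslant r(d+r),\qquad \frac{s(s-1)}2>n+2 .
\end{equation}
Replacing $s$ by $s+e$ increases $n$ by $(b+1)e\leqslant2be$. So every sufficiently large $n$ occurs for some choice of $s$ and $a$.

Consider the polynomial ring
\begin{equation*}
 \cR=\CC[m_0,\dots,m_N,\ z_0,\dots,z_d,\ x_1,\dots,x_s,\ u_1,\dots,u_r]
\end{equation*}
with the bigrading
\begin{equation*}
 \deg m_i=(0,1),\qquad \deg z_i=(1,0),\qquad \deg x_i=(1,-b),\qquad \deg u_i=(1,-2b).
\end{equation*}
The torus $(\CC^*)^2$ acts freely on the variety $\cU=\{m\neq0,\ (z,x,u)\neq0\}$ of dimension $n+2$. The quotient $P$ is a $\PP^q$-bundle over $\PP^N$ with Cox ring $\cR$. The line bundle $\cO_P(i,j)$ is ample for $i,j>0$, and
\begin{equation*}
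 -K_P=\cO_P(q+1,\ N+1-sb-2rb)=\cO_P(q+1,\ a-b).
\end{equation*}

Put $\mathcal{M}=\cO_P(q,-b)$. If $F\in\cR_{(2q,-2b)}$ defines a smooth divisor on $P$, then the double cover $X=\{y^2=F\}$ is smooth, and $-K_X$ is the pullback of $\cO_P(1,a)$. So $X$ is a Fano manifold, and
\begin{equation}\label{eq_Rk}
 R_k=\cR_{(k,\,ka)}\oplus y\,\cR_{(k-q,\,ka+b)} .
\end{equation}

Now let $W$ satisfy Condition \ref{condA}, and let $\widehat W\subset\CC^{d+1}\setminus\{0\}$ be the cone over it. Write an element of $\cR$ as $f=\sum m^\mu x^\xi u^\upsilon\,h_{\mu\xi\upsilon}(z)$, and define its \emph{weight} by
\begin{equation*}
 w(f)=\min\bigl(2q|\upsilon|+|\xi|+e\ord_{\widehat W}h_{\mu\xi\upsilon}\bigr).
\end{equation*}
This is the valuation of a weighted blow-up of the smooth subvariety
\begin{equation*}
 \Gamma=\{x=u=0,\ z\in\widehat W\}\subset\cU .
\end{equation*}
Let $\cN$ be the total space of the normal bundle of $\Gamma$. Its points are tuples $(m,z,\nu,x,u)$, where $z\in\widehat W$ and $\nu$ is a normal vector to $\widehat W$ at $z$. We identify $\Gamma$ with the zero section of $\cN$.

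A polynomial $h(z)$ of order $l$ along $\widehat W$ has an initial form $\ini(h)$, which is a function of $(z,\nu)$ homogeneous of degree $l$ in $\nu$. For $f\in\cR$ we let $\ini(f)$ be the sum of the functions $m^\mu x^\xi u^\upsilon\ini(h_{\mu\xi\upsilon})$ over the terms of least weight. It is a function on $\cN$, non-zero if $f\neq0$, and $\ini(fg)=\ini(f)\ini(g)$.

The linear system in Theorem \ref{thm_formula} is
\begin{equation*}
 \cL_W=\{F\in\cR_{(2q,-2b)}\mid w(F)\geqslant2q\}.
\end{equation*}

\subsection{The branch divisor}
Every monomial of bidegree $(2q,-2b)$ has degree $b(2|\upsilon|+|\xi|-2)$ in $m$. So it is divisible by some $u_i$ or by some $x_ix_j$. The part of $F\in\cL_W$ which is linear in $u$ and free of $x$ has the form $\sum_i u_i\ell_i(z)$, and $\ell_1,\dots,\ell_r$ can be arbitrary forms of degree $2q-1$.

\begin{lemma}\label{lemma_general}
 A general $F\in\cL_W$ has weight $2q$ and satisfies the following conditions.
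 \begin{itemize}
  \item[\textup{(B1)}] The divisor of $F$ on $P$ is smooth.
  \item[\textup{(B2)}] The matrix $(\partial^2F/\partial x_i\partial x_j)$ has rank at least $2$ at every point of $\cU\setminus\Gamma$. The same holds for $\ini(F)$ at every point of $\cN$ with $(\nu,x)\neq0$.
  \item[\textup{(B3)}] Every non-trivial linear combination of $\ell_1,\dots,\ell_r$, restricted to $W$, vanishes to order at most $r$ at every point.
 \end{itemize}
\end{lemma}

\begin{proof}
 The space $\cL_W$ contains the following polynomials, where $m_j^*$ is the power of $m_j$ required by the bidegree:
 \begin{equation*}
  m_j^*\,u_l^{2q},\qquad m_j^*\,u_l^{2q-2}x_ix_{i'},\qquad m_j^*\,x^\xi\ \ (|\xi|=2q),\qquad x_ix_{i'}\,g^{(2q-2)/e}\ \ \bigl(g\in H^0(\cI_W(e))\bigr).
 \end{equation*}
 Those of the third type have weight $2q$.

 The first and third types show that the base locus of $\cL_W$ is $\{x=u=0\}$. Along this locus $\partial F/\partial u_i=\ell_i(z)$. Since $r>d$, general forms $\ell_1,\dots,\ell_r$ have no common zero on $\PP^d$. Together with Bertini's theorem this gives (B1).

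 Fix a point of $\cU\setminus\Gamma$. The linear map sending $F$ to its Hessian in $x$ at this point is onto the space of symmetric $s\times s$ matrices. Indeed, we use the second type if $u\neq0$, and the third type if $x\neq0$. If $x=u=0$, then $z\neq 0$ and $z\notin\widehat W$, and we use the fourth type.

 Similarly, fix a point of $\cN$ with $(\nu,x)\neq0$, and send $F$ to the Hessian of its part of weight $2q$. This map is onto by the third type if $x\neq0$. If $\nu\neq0$, it is onto by the fourth type, since the differentials of the forms $g$ span the conormal spaces of $\widehat W$.

 Symmetric matrices of rank at most $1$ have codimension $s(s-1)/2$. By \eqref{eq_s} this exceeds $\dim\cU=\dim\cN$, and (B2) follows by counting dimensions.

 Finally, the pairs formed by a point of $W$ and a non-trivial linear combination up to scaling form a variety of dimension $r$. Vanishing to order at least $r+1$ imposes $r+1$ independent conditions on the $\ell_i$, because $2q-1\geqslant r$. This gives (B3).
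\end{proof}

For the rest of this section we fix $F$ as in Lemma \ref{lemma_general}. Linear changes of the variables $m$, and of the variables $u$, preserve the weight and conditions (B1)--(B3).

\begin{notation}\label{notation_slice}
 Let $(U,G)$ be either $(\cU,F)$ or $(\cN,\ini(F))$. For $f\in\cR$ we put $\overline f=f$ in the first case and $\overline f=\ini(f)$ in the second. Let $p\in U\setminus\Gamma$. After linear changes of variables we may assume that $m_1,\dots,m_N,u_2,\dots,u_r$ vanish at $p$. Let $\varphi=(\varphi_1,\dots,\varphi_l)$ be the list of these variables, with $u_1$ added if $u_1(p)=0$. The \emph{slice} through $p$ is the smooth irreducible variety $U_\varphi=\{\varphi=0\}\subset U$.
\end{notation}

\begin{lemma}\label{lemma_slice}
 In Notation \textup{\ref{notation_slice}} we have $\lct_p(G|_{U_\varphi})\geqslant\frac{r+1}{2r}$. Moreover, neither $G$ nor $G|_{U_\varphi}$ is the square of a rational function.
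\end{lemma}

\begin{proof}
 The variables $x$ are among the coordinates on $U_\varphi$. Consider a point of the slice at which the Hessian of $G$ in $x$ has rank at least $2$. The restriction of $G$ to a suitable plane in the $x$-directions is then a unit, or defines a smooth curve, or defines a node. By (L1) the threshold at this point is at least $1$.

 By (B2), for the first assertion it remains to treat the case where $U=\cN$ and $\nu=x=0$ at $p$. Then $u_1(p)\neq0$. Choose a germ of a curve in $\widehat W$ through $z(p)$ which maps isomorphically to a germ of $W$, and let $\zeta$ be a local parameter on it. Restrict $G$ to the product of this germ with the $x$-space, keeping $m$ and $u$ fixed and $\nu=0$. The only terms of weight $2q$ which survive give
 \begin{equation*}
  u_1(p)\,\ell_1(\zeta)+f(x),
 \end{equation*}
 where $f$ is a form of degree $2q$. By (B3) the first summand has order at most $r$, and we may assume that this order is positive.

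 By (B2) the Hessian of $f$ has rank at least $2$ at all $x\neq0$, so $\dv f$ is lc away from the origin. Blowing up the origin we find $\lct_0(f)=s/(2q)$. By \eqref{eq_s},
 \begin{equation*}
  \frac1r+\frac s{2q}=\frac1r+\frac12-\frac{d+r}{2q}\geqslant\frac{r+1}{2r}.
 \end{equation*}
 The first assertion now follows from (L3) and (L1).

 For the second one, take a point of $U_\varphi$ with $z\notin\widehat W\cup\{0\}$ if $U=\cU$, and with $\nu\neq0$ if $U=\cN$. Condition (B2) applies on the whole $x$-space through this point. So $G$ is a non-constant polynomial on that space, and it has a zero there. At this zero both $G|_{U_\varphi}$ and $G$ have threshold $1$. Hence their divisors have a component of multiplicity one.
\end{proof}

The next estimate does not depend on $s$. This is what allows us to fix $b$ first and then take $s$ large.

\begin{lemma}\label{lemma_mult}
 In Notation \textup{\ref{notation_slice}}, let $h\in\cR$ be a non-zero bihomogeneous polynomial which does not involve the variables $\varphi$. Assume that all its monomials have degree at most $\rho$ in $(z,x)$. Then
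 \begin{equation*}
  \mult_p\bigl(\overline h|_{U_\varphi}\bigr)\leqslant(\gamma+1)\rho .
 \end{equation*}
\end{lemma}

\begin{proof}
 Multiplicity does not drop under restriction to a smooth subvariety. Besides $z$ and $x$, the polynomial $h$ can involve only $m_0$ and, if it is not in the list $\varphi$, the variable $u_1$. These do not vanish at $p$, and we fix their values. By bihomogeneity their exponents in a monomial are determined by the degrees in $z$ and in $x$.

 If $U=\cU$, we are left with a non-zero polynomial in $(z,x)$ of degree at most $\rho$, and the claim follows.

 Let $U=\cN$. The function $\ini(h)$ is a sum of terms $m_0^\mu u_1^\upsilon x^\xi\ini(h')$, where $h'$ is a form in $z$ of some degree $j$ and of some order $i\leqslant j$ along $W$, and $|\xi|+j\leqslant\rho$. Since $2q\upsilon+|\xi|+ei=w(h)$, the pair $(\xi,i)$ determines $\upsilon$, and hence $j$ and $\mu$. So no cancellation occurs when we fix $m_0$ and $u_1$ and restrict $z$ to a germ of a curve with parameter $\zeta$, as in the previous proof. We get a non-zero polynomial in $(\nu,x)$ of degree at most $\rho$ whose coefficients are functions of $\zeta$.

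 The form $\ini(h')$ is a non-zero section of $\mathrm{Sym}^iN_W^*\otimes\cO_W(j)$, where $N_W^*$ is the conormal bundle of $W$ in $\PP^d$. By the Euler sequence this is a subbundle of a sum of copies of $\cO_W(j-i)$. So the section vanishes to order at most $\gamma\rho$ at every point of $W$. Thus our function equals $\zeta^c\,\Phi(\zeta,\nu,x)$, where $c\leqslant\gamma\rho$ and $\Phi(0,\nu,x)$ is a non-zero polynomial of degree at most $\rho$. Its multiplicity at $p$ is at most $\gamma\rho+\rho$.
\end{proof}

\subsection{The valuation $w$}
We extend the weight by putting $w(g_0+yg_1)=\min\{w(g_0),\,q+w(g_1)\}$, and we extend initial forms accordingly. These are now functions on $\{y^2=\ini(F)\}\subset\cN\times\mathbb{A}^1$, which is integral by Lemma \ref{lemma_slice}. So $w$ defines a valuation on $X$. Its restriction to $P$ is the weighted blow-up of the image of $\Gamma$, with $r$ weights equal to $2q$, with $s$ weights equal to $1$ and with $d-1$ weights equal to $e$. Hence $w$ is divisorial, and by (L4)
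\begin{equation}\label{eq_A}
 A:=A_X(w)=2qr+s+(d-1)e-q=2qr-d-e-1 .
\end{equation}

The monomials $m^\mu z^\zeta x^\xi u^\upsilon$ of bidegree $(k,ka)$ are the lattice points of $k\Delta$, where
\begin{equation*}
 \Delta=\bigl\{(\mu,\zeta,\xi,\upsilon)\geqslant0\ \big|\ |\zeta|+|\xi|+|\upsilon|=1,\ \ |\mu|+2b|\zeta|+b|\xi|=2b+a\bigr\}.
\end{equation*}
After division by $k$, the exponents of the monomials in each summand of \eqref{eq_Rk} become equidistributed in $\Delta$. By symmetry the coordinates of the barycenter of $\Delta$ take one value in each of the four groups. We denote these positive rational numbers by $\overline\mu$, $\overline\zeta$, $\overline\xi$ and $\overline\upsilon$. We also need the affine function
\begin{equation}\label{eq_rho}
 \rho=\frac{2b+a-\mu_1-\dots-\mu_N}{b}=\frac{\mu_0}{b}+2|\zeta|+|\xi|\ \geqslant\ |\zeta|+|\xi|
\end{equation}
on $\Delta$, and its mean value $\overline\rho$.

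\begin{lemma}\label{lemma_numbers}
 We have
 \begin{equation}\label{eq_S}
  S(w)=2qr\,\overline\upsilon+s\,\overline\xi+e(d+1)\,\overline\zeta\cdot S(W).
 \end{equation}
 The number $\lambda=A/S(w)$ is greater than $1$ and satisfies
 \begin{equation}\label{eq_ineq}
  \lambda\overline\upsilon\leqslant1,\qquad \lambda\overline\mu\leqslant1,\qquad 2(\gamma+1)\lambda\overline\rho\leqslant\frac1{r+1}.
 \end{equation}
\end{lemma}

\begin{proof}
 For each $j$ choose a basis of $H^0(\PP^d,\cO(j))$ compatible with $\ord_W$. The products of its elements with the monomials in $m,x,u$, and with $1$ or $y$, give a basis of $R_k$ compatible with $w$. The mean order along $W$ in degree $j$ is $jS(W)+o(j)$. This proves \eqref{eq_S}.

 Next we show that $\overline\rho\leqslant4e/b$. Forgetting $\upsilon$ maps $\Delta$ into the simplex
 \begin{equation*}
  \Delta'=\{(\mu,\zeta,\xi)\geqslant0\mid |\mu|+2b|\zeta|+b|\xi|=2b+a\}.
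 \end{equation*}
 The image of the Lebesgue measure has density proportional to $\psi=\max\{0,1-|\zeta|-|\xi|\}^{r-1}$. The simplex $\Delta'$ has $N+s+d+2$ barycentric coordinates, and $b\rho/(2b+a)$ is the sum of $s+d+2$ of them.

 View $\Delta'$ as the join of the face $\{\rho=0\}$ with the opposite face. Along every segment of the join, $\psi$ is a non-increasing function of $\rho$. So the mean of $\psi$ on a level set of $\rho$ does not increase with the level. By Chebyshev's inequality, $\overline\rho$ is at most the mean of $\rho$ for the uniform measure on $\Delta'$. Since $2b+a\leqslant4be$ and $N+1\geqslant b(s+2r-1)\geqslant b(s+d+2)$, we get
 \begin{equation*}
  \overline\rho\leqslant\frac{2b+a}{b}\cdot\frac{s+d+2}{N+s+d+2}\leqslant\frac{4e}b .
 \end{equation*}

 By \eqref{eq_rho} it follows that $r\overline\upsilon\geqslant1-\overline\rho\geqslant\frac12$. From $A\leqslant2qr$ and $S(w)\geqslant2qr\overline\upsilon$ we obtain $\lambda\overline\upsilon\leqslant1$, and therefore $\lambda\leqslant2r$. Hence
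 \begin{equation*}
  \lambda\overline\mu\leqslant2r\cdot\frac{2b+a}{N+1}\leqslant\frac{8er}s\leqslant1,\qquad
  2(\gamma+1)\lambda\overline\rho\leqslant\frac{16\,e(\gamma+1)r}{b}=\frac1{r+1}.
 \end{equation*}
 Finally, $S(W)\leqslant1$ and $e\leqslant2q$ give $S(w)\leqslant2q$. By \eqref{eq_A} we get $\lambda>r-1>1$.
\end{proof}

\subsection{Computation of the stability threshold}

\begin{proof}[Proof of Theorem \textup{\ref{thm_formula}}]
 By \eqref{eq_A} and \eqref{eq_S} we have $1/\lambda=c_1+c_2S(W)$, where the positive rational numbers $c_1$ and $c_2$ do not depend on $W$. Clearly $\delta(X)\leqslant\lambda$. Let $v$ be the order of vanishing along a prime divisor over $X$, and let $\lambda'<\lambda$ be a positive rational number. It suffices to show that
 \begin{equation}\label{eq_goal}
  A_X(v)\geqslant\lambda'S_k(v)\quad\text{for all large }k.
 \end{equation}

 The variety $\widehat X=\{y^2=F\}\subset\cU\times\mathbb{A}^1$ is a torus torsor over $X$, and the elements of $R_k$ are functions on it. The pullback of our prime divisor gives a valuation on $\widehat X$ with the same log discrepancy and the same values on $R_k$. We denote it by $v$ too.

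 \medskip
 \emph{Step 1. The choice of a point.} Suppose first that the center of $v$ does not lie over $\Gamma$. Then we put $(U,G)=(\cU,F)$ and choose a closed point $\widetilde p$ of the center whose image $p\in U$ is not in $\Gamma$.

 Now suppose that the center lies over $\Gamma$. Then we put $(U,G)=(\cN,\ini(F))$ and pass to a weighted deformation to the normal cone. We restrict $m$ and $z$ to affine open sets over which the center is non-empty, and on which $\widehat W$ is defined by functions $\omega_1,\dots,\omega_{d-1}$ of $z$ with independent differentials. Introduce new variables by
 \begin{equation*}
  \omega_i(z)=\sigma^e\omega_i',\qquad x_i=\sigma x_i',\qquad u_i=\sigma^{2q}u_i',\qquad y=\sigma^qy'.
 \end{equation*}
 The first group of equations defines a smooth variety with coordinates $(\sigma,m,z,\omega',x',u')$. The function $F'=\sigma^{-2q}F$ is regular on it, and we put $X'=\{y'^2=F'\}$. The divisor $E'=\{\sigma=0\}$ on $X'$ is an open subset of $\{y^2=\ini(F)\}$. For $f\in R_k$ the function $\sigma^{-w(f)}f$ is regular on $X'$ and restricts to $\ini(f)$ on $E'$.

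 The natural map $X'\to\widehat X\times\mathbb{A}^1_\sigma$ is birational. A local generator of the canonical bundle of a double cover is a volume form of the base divided by $y$. So by \eqref{eq_A} the relative canonical divisor of this map is $A\cdot E'$.

 Consider the positive rational number
 \begin{equation*}
  \kappa=\min\Bigl\{\frac{v(\omega_i)}e,\ v(x_i),\ \frac{v(u_i)}{2q}\Bigr\},
 \end{equation*}
 where the minimum is over all indices, and define $v'(\sum f_i\sigma^i)=\min_i\,(v(f_i)+i\kappa)$. This is a multiple of a divisorial valuation on $\widehat X\times\mathbb{A}^1$, and its log discrepancy with respect to the boundary $\{\sigma=0\}$ is $A_X(v)$. By the choice of $\kappa$ it has a center on $X'$. This center lies in $E'$ and is not contained in $\{\omega'=x'=u'=0\}$. We choose a closed point $\widetilde p$ of the center outside this locus, and let $p\in\cN\setminus\Gamma$ be its image.

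 By Lemma \ref{lemma_slice} and the first assertion of Lemma \ref{lemma_local}, both $X'$ and $E'$ are normal at $\widetilde p$. Near this point we have
 \begin{equation}\label{eq_discrepancy}
  A_X(v)=A_{X',\,(1-A)E'}(v').
 \end{equation}

 In both cases we now use Notation \ref{notation_slice} at $p$, and we put $V=\{y^2=G\}\subset U\times\mathbb{A}^1$.

 \medskip
 \emph{Step 2. The choice of a basis.} By \eqref{eq_Rk} every $f\in R_k$ has a unique expansion $f=\sum_\alpha\varphi^\alpha f_\alpha$, in which the $f_\alpha$ have degree at most one in $y$ and do not involve $\varphi$. Its weight is the least weight of a summand.

 We define the \emph{leading summand} of a non-zero $f$ as follows. If $U=\cU$, it is the non-zero summand for which $\alpha$ is lexicographically smallest. If $U=\cN$, it is the one for which $(w(\varphi^\alpha f_\alpha),\alpha)$ is lexicographically smallest. These orders define a filtration of $R_k$. Choose a basis $f_1,\dots,f_{M_k}$ compatible both with this filtration and with $v$. Let $\varphi^{\alpha(i)}g_i$ be the leading summand of $f_i$, and put
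 \begin{equation*}
  f=f_1\cdots f_{M_k},\qquad \alpha=\sum_i\alpha(i),\qquad t=\frac{\lambda'}{kM_k}.
 \end{equation*}
 Then $t\,v(f)=\lambda'S_k(v)$.

 A given exponent occurs among the $\alpha(i)$ as many times as the dimension of the corresponding summand of $R_k$. So the $\alpha(i)$ are distributed exactly as the exponents of $\varphi$ in the monomial basis. Thus each $t\alpha_j$ tends to $\lambda'\overline\mu$ or to $\lambda'\overline\upsilon$. By \eqref{eq_ineq}, for large $k$ we have
 \begin{equation}\label{eq_exponents}
  t\alpha_j\leqslant1\quad\text{for all }j.
 \end{equation}

 \medskip
 \emph{Step 3. Log canonicity on $V$.} Consider the function $\overline f=\prod_i\overline{f_i}$ on $V$. Divide it by $\varphi_1^{\alpha_1}$ and restrict it to $\varphi_1=0$, then divide by $\varphi_2^{\alpha_2}$ and restrict to $\varphi_2=0$, and so on. All the quotients are regular, and the final result is the function $\prod_i\overline{g_i}$ on the double cover of $U_\varphi$.

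 Write $g_i=g_{i0}+yg_{i1}$ and put $h_i=g_{i0}^2-F|_{\varphi=0}\cdot g_{i1}^2$. By Lemma \ref{lemma_slice} the norm of $\overline{g_i}$ is non-zero. So this norm is equal to $\overline{h_i}$.

 The polynomial $\varphi^{2\alpha(i)}h_i$ has bidegree $(2k,2ka)$. Let $\beta_i$ be the sum of the exponents of $m_1,\dots,m_N$ in $\varphi^{\alpha(i)}$, and put $\rho_i=(k(2b+a)-\beta_i)/b$. By \eqref{eq_rho} all monomials of $h_i$ have degree at most $2\rho_i$ in $(z,x)$. By Step 2, the number $\frac1{kM_k}\sum_i\rho_i$ tends to $\overline\rho$. Lemma \ref{lemma_mult} and \eqref{eq_ineq} now give, for large $k$,
 \begin{equation*}
  t\cdot\mult_p\Nm\Bigl(\prod_i\overline{g_i}\Bigr)\leqslant2(\gamma+1)\,t\sum_i\rho_i\leqslant\frac1{r+1}.
 \end{equation*}
 Together with \eqref{eq_exponents} and Lemma \ref{lemma_slice}, this verifies the assumptions of Lemma \ref{lemma_local}. Hence $(V,t\dv\overline f)$ is lc at $\widetilde p$.

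 \medskip
 \emph{Step 4. Conclusion.} If $U=\cU$, then $V=\widehat X$ and $\widetilde p$ lies on the center of $v$. So $A_X(v)\geqslant t\,v(f)$, which is \eqref{eq_goal}.

 Let $U=\cN$, and put $f'=\sigma^{-w(f)}f$. By Step 3 and (L1) the pair $(X',E'+t\dv f')$ is lc at $\widetilde p$. For large $k$ we have $t\,w(f)\leqslant\lambda'S_k(w)\leqslant A$, since $\lambda'S(w)<A$. Therefore
 \begin{equation*}
  (1-A)E'+t\dv f=\bigl(1-A+t\,w(f)\bigr)E'+t\dv f'\ \leqslant\ E'+t\dv f'.
 \end{equation*}
 So $v'$ has non-negative log discrepancy with respect to the left-hand side. By \eqref{eq_discrepancy} this log discrepancy is $A_X(v)-t\,v(f)$, and \eqref{eq_goal} follows again.
\end{proof}

\section{Curves on blow-ups of the plane at ten points}\label{sect_ten}

\subsection{Construction}
Let $\Sigma\subset(\PP^2)^{10}$ be the variety of ten distinct points, and let $Z_t$ be the blow-up of the plane at $t\in\Sigma$. We identify the Picard groups of all $Z_t$ by means of the class $h$ of a line and the exceptional classes $E_1,\dots,E_{10}$. The canonical class $K=-3h+\sum E_i$ has square $-1$. Put
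\begin{equation*}
 L=9h-3(E_1+\dots+E_8)-2E_9-E_{10},\qquad R=E_1-E_2,\qquad \theta=L+\sqrt2\,R .
\end{equation*}
The classes $L$, $R$ and $K$ are pairwise orthogonal, and $L^2=4$, $R^2=-2$, $\theta^2=0$.

For $i\geqslant1$ define positive integers $p_i$ and $q_i$ by $p_i+q_i\sqrt2=(3+2\sqrt2)^i$, and put $\beta_i=q_iL+p_iR$. These classes lie in one orbit of an isometry of $\mathbb{Z}L\oplus\mathbb{Z}R$ which has $\theta$ as an eigenvector. They are pairwise non-proportional. Since $p_i^2-2q_i^2=1$, they satisfy
\begin{equation}\label{eq_beta}
 \beta_i^2=-2,\qquad K\cdot\beta_i=0,\qquad h\cdot\beta_i>0,\qquad \theta\cdot\beta_i=2\sqrt2\,(\sqrt2\,q_i-p_i)<0 .
\end{equation}

We shall specialize the points to a cuspidal cubic $Q$. Identify its smooth locus with the additive group $\CC\cong\mathrm{Pic}^0(Q)$, with the origin at the flex. Let $\Sigma_Q\subset\CC^{10}$ be the set of configurations $t=(t_1,\dots,t_{10})$ of distinct smooth points of $Q$. For $t\in\Sigma_Q$ the strict transform $D\cong Q$ is an anticanonical curve on $Z_t$. An integral class $c_0h-\sum c_jE_j$ orthogonal to $K$ restricts to the trivial line bundle on $D$ if and only if
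\begin{equation}\label{eq_period}
 c_1t_1+\dots+c_{10}t_{10}=0 .
\end{equation}
For a non-zero class this linear form is non-zero.

\subsection{Nefness of $\theta$}
The next lemma is well known, see for example \cite{dF10}. We include the short proof.

\begin{lemma}\label{lemma_nef}
 Let $\xi$ be a real class with $K\cdot\xi=0$, $\xi^2\geqslant0$ and $h\cdot\xi>0$.
 \begin{itemize}
  \item[\textup{(1)}] If $t\in\Sigma_Q$ has coordinates linearly independent over $\QQ$, then $\xi$ is nef on $Z_t$.
  \item[\textup{(2)}] If $t\in\Sigma$ is very general, then $\xi$ is nef on $Z_t$. It is ample if moreover $\xi$ is integral and $\xi^2>0$.
 \end{itemize}
\end{lemma}

\begin{proof}
 Let $t$ be as in (1), and let $C\neq D$ be an irreducible curve. By \eqref{eq_period} it meets $D$, so $K\cdot C<0$. By adjunction, either $C^2\geqslant0$ or $C$ is a $(-1)$-curve. In the second case $(C-K)^2=0$ and $\xi\cdot C=\xi\cdot(C-K)$. In both cases the Hodge index theorem gives $\xi\cdot C\geqslant0$, with strict inequality if $\xi^2>0$. Since $\xi\cdot D=0$, this proves (1).

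 By semicontinuity, a class which is effective on a very general $Z_t$ is effective on all of them. So $\xi$ is nef on a very general $Z_t$. Moreover, if $\xi^2>0$, a curve orthogonal to $\xi$ must have class $-kK$ for some $k>0$.

 To exclude this, take nine points on $Q$ with linearly independent coordinates and a tenth point outside $Q$. On the blow-up of the nine points the strict transform of $Q$ has square zero and meets every other irreducible curve. So $kQ$ is the only curve of degree $3k$ with multiplicity at least $k$ at these nine points, and it misses the tenth one. Thus $-kK$ is not effective on a very general $Z_t$, and the Nakai--Moishezon criterion completes the proof.
\end{proof}

The following statement is a quadratic version of the example in \cite{Les14}.

\begin{lemma}\label{lemma_dense}
 The set of $t\in\Sigma$ such that $\theta$ is not nef on $Z_t$ is Zariski dense.
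\end{lemma}

\begin{proof}
 Let $\Sigma_i\subset\Sigma$ be the closed set on which $\beta_i$ is effective. By \eqref{eq_beta} the class $\theta$ is not nef there. We have $\chi(\beta_i)=0$ by Riemann--Roch, and $h^2(\beta_i)=0$ for all $t$. So the cohomology of $\beta_i$ is computed, locally on $\Sigma$, by a map between two vector bundles of the same rank, and $\Sigma_i$ is the zero set of its determinant. By Lemma \ref{lemma_nef} we have $\Sigma_i\neq\Sigma$. Hence all components of $\Sigma_i$ are divisors.

 Let $t\in\Sigma_Q$ satisfy equation \eqref{eq_period} for the class $\beta_i$. Then there is an exact sequence
 \begin{equation*}
  0\to\cO(K+\beta_i)\to\cO(\beta_i)\to\cO_D\to0 .
 \end{equation*}
 Since $h^2(K+\beta_i)=h^0(-\beta_i)=0$ and $h^1(\cO_D)=1$, we get $h^0(\beta_i)=h^1(\beta_i)\geqslant1$. So $\Sigma_i$ contains the intersection of $\Sigma_Q$ with a hyperplane of $\CC^{10}$, and these hyperplanes are pairwise distinct.

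 Suppose that $\bigcup_i\Sigma_i$ is not dense. Then it consists of finitely many prime divisors, so it is closed. It contains a dense subset of $\Sigma_Q$, and hence all of $\Sigma_Q$. This contradicts Lemma \ref{lemma_nef}(1).
\end{proof}

\subsection{Proof of Theorem \ref{thm_curves}}
The classes $L$ and $L-R$ have squares $4$ and $2$. By Lemma \ref{lemma_nef} and the openness of ampleness, both are ample on $Z_t$ for all $t$ in a non-empty affine open set $T\subset\Sigma$. We shrink $T$ freely in what follows.

For some $l$ the class $H=lL$ embeds the family of surfaces $Z_t$ into $\PP^d\times T$. Choose $e_0$ such that all $\cI_{Z_t}(e_0)$ are globally generated. Then choose $l'$ so large that $l'(L-R)$ is relatively very ample and
\begin{equation*}
 \varepsilon:=(2-\sqrt2)\,\frac l{l'}<\frac1{e_0}.
\end{equation*}
By Bertini's theorem there is a smooth family of irreducible curves $W_t\in|l'(L-R)|$. They satisfy Condition \ref{condA} for some $e$ and $\gamma$ independent of $t$. On $Z_t$ we have
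\begin{equation*}
 H-\varepsilon W_t=(\sqrt2-1)\,l\,\theta,\qquad \theta\cdot H>0 .
\end{equation*}
So Lemma \ref{lemma_volume} applies to the blow-up $Y_t$ of $\PP^d$ along $W_t$.

Let $t_0\in T$ be very general. Then $\theta$ is nef on $Z_{t_0}$, and all the numbers $h^0(Y_t,kH-jE)$ take their least values at $t_0$. So $S_0=S(W_{t_0})$ does not depend on $t_0$, and
\begin{equation}\label{eq_semicontinuity}
 \vol_{Y_t}(H-\tau E)\geqslant\vol_{Y_{t_0}}(H-\tau E)\quad\text{for all }t\in T\text{ and }\tau\geqslant0 .
\end{equation}
By Lemma \ref{lemma_volume}, for $0<\tau<\varepsilon$ the right-hand side is the intersection number $(H-\tau E)^d$, which is constant in the family.

If $\theta$ is not nef on $Z_t$, the same lemma shows that \eqref{eq_semicontinuity} is strict for some $\tau<\varepsilon$. Since the volume is continuous, integration gives $S(W_t)>S_0$. Such points $t$ are Zariski dense by Lemma \ref{lemma_dense}. \qed

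\subsection{Proof of Theorem \ref{thm_main}}
Take the curves $W_t$ from Theorem \ref{thm_curves}, and apply Theorem \ref{thm_formula} with any sufficiently large $n$. The space $\cL_{W_t}$ is defined by finitely many vanishing conditions along $W_t$. So after shrinking $T$ these spaces form a vector bundle over $T$.

Let $B$ be the set of pairs $(t,F)$ in this bundle such that $F$ defines a smooth divisor on $P$ and the corresponding double cover has stability threshold greater than $1$. By Theorem \ref{thm_lsc} it is open, and by Theorem \ref{thm_formula} it meets every fiber of the bundle. Thus $B$ is smooth and irreducible, and the double covers form a smooth family $\mathcal{X}\to B$ of K\"ahler--Einstein Fano manifolds. Put
\begin{equation*}
 \delta_t=\frac1{c_1+c_2S(W_t)},\qquad \delta_\infty=\frac1{c_1+c_2S_0}.
\end{equation*}
For every $t$ the stability threshold equals $\delta_t$ on a dense open subset of the fiber $B_t$. By Theorem \ref{thm_curves}, each of the conditions $\delta_t=\delta_\infty$ and $\delta_t<\delta_\infty$ holds on a Zariski dense subset of $T$. This proves (1).

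Let $\eta>0$. By Theorem \ref{thm_lsc} the inequality $\delta>\delta_\infty-\eta$ defines a non-empty open subset of $B$. By (1) this subset contains a point at which $\delta<\delta_\infty$. So the stability threshold takes a value in every interval $(\delta_\infty-\eta,\delta_\infty)$, which proves (2). \qed

\end{document}
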